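\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\cpi}{C_{\mathsf{PI}}}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\mm}{\,\|\,}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\polylog}{polylog}

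\title{Polytope Sampling from a Cold Start in $m^{2.4}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We sample uniformly from an arbitrary polytope with $m$ constraints in
$\Ot(m^{12/5})$ arithmetic operations, with no warm start and no assumption on
its position. For centrally symmetric polytopes the bound is
$\Ot(m^{\omega}+m^{9/4})$, the current matrix multiplication time. For
$m=\OO(n)$ constraints in dimension $n$, the best earlier bound was
$\Ot(n^{\omega+1})\approx n^{3.37}$.

The algorithm avoids the two costly parts of the usual pipeline.
(1) Rounding normally uses at least $n$ samples. We compute the covariance of a
polytope, up to a constant factor, from \emph{polylogarithmically many} samples
in matrix multiplication time.
(2) A warm start normally takes $\sqrt n$ annealing phases. We use no warm
starts, and instead run a sampler whose metric adapts to its own trajectory,
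charging the resulting bias to relative entropy.
\end{abstract}

\tableofcontents

\section{Introduction}

Uniform sampling from a polytope $\K=\{x\in\R^n:Ax\le b\}$, with
$A\in\R^{m\times n}$, is the basic explicit instance of logconcave sampling. It
underlies volume computation and the analysis of metabolic networks, and it
stands to convex-body sampling as linear programming stands to convex
optimization. We study its total arithmetic cost when the algorithm receives
only $A$, $b$ and an interior point. In particular, we pay for rounding and for
initialization.

\paragraph{Rounding and warm starts.}
Since Dyer, Frieze and Kannan \cite{DFK91}, general-purpose samplers have been
fast under two conditions: the body is well rounded, and the initial
distribution is close to the target. Gaussian cooling \cite{CV18} obtains the
second condition from the first with $\Ot(n^3)$ membership queries. For
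near-isotropic inputs, Kook and Vempala lowered this to $n^{2.75}$ \cite{KV25}
and then to $n^{2.5}$ \cite{KV26}. Rounding itself took $n^{3.5}$ queries
\cite{JLLV26} until Liu, Peng, Stepin and Tang \cite{LPST26} gave a cubic
algorithm, using the analysis of reflected kinetic dynamics by Eberle and
L\"orler \cite{EL26}.

For explicit polytopes, one line of work implements these walks efficiently
\cite{MV19,JLLV26}, reaching $\Ot(mn^{3.69})$ operations. Another, begun by the
Dikin walk \cite{KN12}, replaces rounding by the local metric of a barrier. Its
latest result, due to Gu, Shi, Tian and Yang \cite{GSTY26}, is
$\Ot(m^2n^{\omega-1})$ operations from a cold start. For $m=\OO(n)$ this is
$n^{\omega+1}$, a factor $n$ above the current cost of linear programming
\cite{CLS21}.

Two natural barriers lie in between. An empirical covariance needs $n$ samples.
Annealing through warm starts takes about $\sqrt n$ phases, so a single
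matrix--vector product per phase already costs $n^{2.5}$.

\begin{question}
Can an arbitrary polytope with $\OO(n)$ facets be sampled from a cold start in
fewer than $n^{2.5}$ operations? How close can sampling come to solving a
linear system?
\end{question}

We answer the first question affirmatively, with exponent $12/5$
(\textbf{Result 4}). For symmetric polytopes we reach the current matrix
multiplication time (\textbf{Result 3}). A faster sampler for that class would
give a faster dense linear solver, since a uniform point $(x,t)$ of
$\{\|Ax-tb\|_\infty\le\delta,\ |t|\le1\}$ yields the approximate solution $x/t$
of $Ax=b$.

\paragraph{Rounding from few samples.}
A single sample says little about the covariance. A short trajectory started
at that sample says much more, because it meets about $n$ facets.

\begin{question}
Do the facets met by a few trajectories determine the covariance?
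\end{question}

They do, up to a constant factor, and the information can be extracted in
matrix multiplication time (\textbf{Result 2}). This does not conflict with the
cubic oracle lower bound for rounding in \cite{LPST26}, which comes from
locating the centroid. We never locate the centroid.

\paragraph{What is not settled here.}
Our algorithms use the list of constraints. They do not improve the query
complexity for general convex bodies in arbitrary position. For polytopes
without symmetry, a gap remains between $12/5$ and $\omega<2.372$.

\subsection{Results}

Throughout, $\pi$ is the uniform distribution on $\K$, and time means
operations on a real RAM.

\paragraph{Result 1: Truncated Gaussians without warmness (\S\ref{sec:billiard}).}
Our basic sampler, the \emph{thermal billiard}, targets
$\mu\propto e^{-V}\ind_\K$ with $V(x)=|x-c|^2/2\sigma^2$. One step from $x_0$ is
as follows.
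\begin{itemize}
\item Draw $v_0\sim\mathcal N(0,I)$ and an exponential time $\tau$ of mean $\sigma$.
\item Follow $\dot x=v$, $\dot v=-\nabla V(x)$. On hitting a facet, keep the
tangential part of $v$ and leave with a fresh inward normal speed of density
$re^{-r^2/2}$.
\item Output $x_\tau$.
\end{itemize}

\begin{thm}[Thermal billiard]\label{thm:billiard}
Let $P$ be the kernel of one step, and let $\KL(\rho\mm\mu)<\infty$.
\begin{enumerate}
\item[(a)] $\KL(\rho P\mm\mu)\le\KL(\rho\mm\mu)$, and
$\KL(\rho P^k\mm\mu)\le\frac32(\frac34)^k\,\KL(\rho\mm\mu)$ for all $k$.
\item[(b)] Let $S\subset\K$ be at distance at least $d$ from the hyperplanes of
a set $I$ of facets. In one step from $\rho$, the expected number of collisions
with $I$ is at most
\[
\frac{4\sigma}{d}\Bigl(\KL(\rho\mm\mu)+\log\frac1{\mu(S)}\Bigr).
\]
\end{enumerate}
\end{thm}

\paragraph{Result 2: Covariance from polylogarithmically many samples (\S\ref{sec:cov}).}

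\begin{thm}[Covariance estimation]\label{thm:cov}
Let $\mu\propto e^{-q}\ind_\K$ for a given convex quadratic $q$, possibly zero,
and suppose $\kappa^{-1}I\preceq\cov\mu\preceq\kappa I$. From
$\polylog(m\kappa/\eps)$ independent samples of $\mu$, one can compute in time
$m^\omega\polylog(m\kappa/\eps)$ a matrix $\widehat\Sigma$ such that, with
probability at least $1-\eps$,
\[
\cov\mu\preceq\widehat\Sigma\preceq C\cov\mu .
\]
\end{thm}

\paragraph{Result 3: Sampling from a coarse location (\S\ref{sec:coarse}).}
These two results give a sampler as soon as we know very roughly where the mass
of $\pi$ lies.

\begin{thm}[Sampling from a coarse location]\label{thm:coarse}
Let $B_1(0)\subset\K\subset B_{34m}(0)$ and $H\ge\sqrt m$. Suppose we are given
$\OO(\log(m/\eps))$ points of $\K$, one of which, $p$, satisfies
$\pi(B_H(p))\ge e^{-H}$. Then we can sample within total variation distance
$\eps$ of $\pi$ in expected time $(m^\omega+m^2\sqrt H)\polylog(m/\eps)$.
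\end{thm}

If $\K=\{\|Ax\|_\infty\le1\}$, a linear change of variables gives $A^\T A=I$ and
hence $B_1(0)\subset\K\subset B_{\sqrt m}(0)$. So we may take $p=0$ and
$H\asymp\sqrt m$.

\begin{cor}[Symmetric polytopes from a cold start]
A polytope $\{\|Ax\|_\infty\le1\}$ can be sampled within total variation
distance $\eps$ in expected time $(m^\omega+m^{9/4})\polylog(m/\eps)$.
\end{cor}

\paragraph{Result 4: Arbitrary polytopes (\S\ref{sec:general}).}
Our main theorem follows by finding a coarse location with $H\approx m^{4/5}$.

\begin{thm}[Polytope sampling from a cold start]\label{thm:main}
Let $\K\subset\R^n$ be given by $m$ linear inequalities, with
$B_r(0)\subset\K\subset B_R(0)$. For any $\eps\in(0,1)$, one can sample within
total variation distance $\eps$ of $\pi$ in expected time
\[
m^{12/5}\polylog\frac{mR}{r\eps}.
\]
Within the same bound one can compute $\widehat\Sigma$ with
$\cov\pi\preceq\widehat\Sigma\preceq C\cov\pi$, with probability at least $1-\eps$.
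\end{thm}

\subsection{Technical overview}

\paragraph{Thermal billiard.}
Hamiltonian motion with specular reflections is a known sampler for truncated
Gaussians \cite{PP14}, and a collision costs $\OO(m)$ once a Gram matrix is
stored \cite{CFPT23}. For smooth potentials, recent work proves accelerated
entropy decay by differentiating the Wasserstein distance to the target twice
along the dynamics \cite{Lu26,MSWW26}; see also \cite{LL26,Bou26}. We use the
same computation, keeping the boundary term and allowing an arbitrary
comparison measure. Because the normal speed is redrawn, every collision
transfers momentum of order one. The boundary term therefore counts collisions,
even far from equilibrium.

\paragraph{Covariance from a trajectory.}
Follow a stationary trajectory and multiply the orthogonal projections onto the
faces it touches. A direction of small variance is annihilated on average,
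while a direction of large variance survives. This is a form of the
Helffer--Sj\"ostrand representation \cite{HS94}. The product is a contraction,
so polylogarithmically many trajectories determine its mean in operator norm.
We then stretch and repeat, in the spirit of \cite{JLLV26}.

The trajectory has more than $m^2$ steps, so it must be simulated with care.
As in \cite{MV19} we ignore distant facets, and we also discard facets hidden
behind another one. At each time scale, all windows together then retain only
$\Ot(m^2)$ pairs of facets. A recursion on time windows computes the whole
product in time $\Ot(m^\omega)$.

\paragraph{Removing the Gaussian.}
We sample from $\pi$ weighted by a wide Gaussian, add the covariance of the
result to the metric, and repeat. If the weighted measure is within relative
entropy $H$ of $\pi$ and the width exceeds $\sqrt H$, each round halves the part
of $\pi$ that the metric fails to cover. This follows from displacement
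convexity and Paouris' inequality.

\paragraph{Finding a coarse location.}
After scaling at the analytic center, the slacks of any point of $\K$ have
$\ell_1$-norm $\OO(m)$. We run the proximal sampler \cite{LST21,CCSW22} and
lower the weight of a facet in the metric whenever its slack passes a threshold
$\Delta$. This resembles width reduction for $\ell_\infty$-regression
\cite{CKMST11,EV19}. A telescoping sum bounds the relative entropy after $N$
steps by $H\approx m\Delta/N$. Steps that would overshoot the threshold are
damped, and there are about $H/\Delta^2$ of them. Balancing
$N\approx H/\Delta^2\approx\sqrt H$ gives $N\approx m^{2/5}$.

A metric that depends on the trajectory destroys stationarity. However, each
change is described by $\OO(\log m)$ bits, and a small linear penalty makes it
release more entropy than it reveals.

\subsection{Preliminaries}\label{sec:prelim}

We count arithmetic operations, elementary functions and scalar uniform or
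Gaussian draws at unit cost. We fix a constant $\omega\in(2,2.376]$ such that
$k\times k$ matrices can be multiplied in time $\OO(k^\omega)$. Inversion,
Cholesky factorization and orthonormal bases then cost the same. One may take
$\omega=2.372$ \cite{ADWXXZ25}, and \cite{OAI26} announces that any
$\omega>9/4$ is admissible. Constants $c,C$ and those in $\lesssim$ depend at
most on $\omega$, and $\Ot$ hides polylogarithmic factors. We have $m>n$, and we
may assume $m$ is large by repeating constraints. We write $\ent$ for
differential entropy and $\|X\|_{L^2}=(\E|X|^2)^{1/2}$.

We use the following facts. See \cite{BGVV14} for (F2)--(F3), \cite{BGL14} for
(F4) and the second half of (F1), and \cite{Vil03} for (F5).

\begin{itemize}
\item[(F1)] A logconcave $\mu$ on $\R^n$ has Poincar\'e constant
$\cpi(\mu)\lesssim\|\cov\mu\|\log 2n$ \cite{Kla23}. For $1$-Lipschitz $f$ and
$t^2\cpi\le1$, we have $\log\E_\mu e^{t(f-\E f)}\lesssim t^2\cpi$.

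\item[(F2)] (Paouris) If $X\in\R^k$ is centered and logconcave with
$\cov X\preceq I$, then $\PP(|X|\ge Ct\sqrt k)\le e^{-t\sqrt k}$ for $t\ge1$.
(Borell) Every logconcave $X$ satisfies $\PP(|X|\ge\frac12\|X\|_{L^2})\ge c$.

\item[(F3)] The support of a logconcave measure contains its covariance
ellipsoid around its mean, and its density at the mean is at least $e^{-n}$
times the maximum. In fixed dimension, an isotropic logconcave density is at
most $Ce^{-c|x|}$.

\item[(F4)] If $\mu$ is $\sigma^{-2}$-strongly logconcave, then
$\cpi(\mu)\le\sigma^2$, $1$-Lipschitz functions are $\sigma^2$-subgaussian, and
$W_2^2(\rho,\mu)\le2\sigma^2\KL(\rho\mm\mu)$ for all $\rho$.

\item[(F5)] Let $\mu$ be logconcave with support $\K$, and let $T$ be the
Brenier map from $\rho\ll\mu$ to $\nu\ll\mu$. Then
$\theta\mapsto\KL(((1-\theta)\mathrm{id}+\theta T)_\#\rho\mm\mu)$ is convex on
$[0,1]$. If $\rho/\mu$ is smooth and positive on $\K$, then
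\[
\KL(\rho\mm\mu)\le\KL(\nu\mm\mu)+\E_\rho\langle\nabla\log(\rho/\mu),x-T(x)\rangle .
\]

\item[(F6)] An $m\times k$ and a $k\times m$ matrix can be multiplied in time
$\Ot(m^2)$ for $k\le m^{0.17}$ \cite{Cop82}, and in time $\OO(m^{2.14})$ for
$k\le m^{0.55}$. The second bound interpolates between exponent $2$ at
$k=m^{0.29}$ \cite{Cop97} and exponent $2.376$ at $k=m$.
\end{itemize}
We also use $\KL(\rho\mm\mu)\ge\rho(S)\log\frac1{\mu(S)}-\log2$ for every event $S$.

\section{Truncated Gaussian sampling without warmness}\label{sec:billiard}

Let $\gamma=\mathcal N(0,I)$. The process $(x_t,v_t)$ is well defined and
preserves $\mu\otimes\gamma$, by the usual argument for billiards. Namely, the
boundary flux measure $|v\cdot\mathbf n|\,e^{-V-|v|^2/2}$ is finite, where
$\mathbf n$ is the outer unit normal. It is preserved by the flow between
collisions, by Liouville's theorem. It is also preserved by the collision rule,
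since its normal speed is independent of the rest and has density $re^{-r^2/2}$.
Under this measure ridges are almost surely missed, and the flight times form a
positive stationary sequence, whose sum diverges. So collisions do not
accumulate, and their stationary rate is finite.

Both parts of Theorem~\ref{thm:billiard} come from one inequality.

\begin{lem}\label{lem:evi}
Let $\rho,\nu$ have finite relative entropy with respect to $\mu$, and let $d_i$
be the distance from the support of $\nu$ to the $i$-th hyperplane. If one step
from $\rho$ hits the facets $i_1,i_2,\dots$, then
\[
\frac{W_2^2(\rho P,\nu)}{2\sigma^2}+3\,\KL(\rho P\mm\mu)+\frac1\sigma\,\E\sum_jd_{i_j}
\le\frac{W_2^2(\rho,\nu)}{2\sigma^2}+2\,\KL(\rho\mm\mu)+\KL(\nu\mm\mu).
\]
\end{lem}

\begin{proof}
We may assume $\rho\le M\mu$ for some $M$. The general case follows by
normalizing $\min(\rho,M\mu)$ and letting $M\to\infty$. Let $\rho_t=\law x_t$
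and $H_t=\KL(\rho_t\mm\mu)$. By invariance and the chain rule,
\begin{equation}\label{eq:energy}
H_t+\E\,\KL(\law(v_t\mid x_t)\mm\gamma)\le H_0 .
\end{equation}

\emph{(1) Smoothing.} Let $y_t=x_t+\zeta$, where $\zeta$ is independent with
density $k\propto\exp(-\sqrt{1+|\cdot|^2/\eta^2})$. Let $p_t$ be the density of
$y_t$, and let $u_t(y)$ and $\Theta_t(y)$ be the mean and covariance of $v_t$
given $y_t=y$. Since $\law(x_t,v_t)\le M\mu\otimes\gamma$, the expected size of
the velocity jumps per unit time is a measure $\beta_t$ on $\partial\K$ of
bounded mass. Since $\K$ is bounded and $\log k$ is Lipschitz, $p_t\asymp k$ and
$u$ is bounded and Lipschitz in $(t,y)$. The constants here may depend on all
the data. We have $\partial_tp+\dv(pu)=0$. For almost every $(t,y)$, the
acceleration $a=\partial_tu+(u\cdot\nabla)u$ satisfies
\begin{equation}\label{eq:momentum}
pa=-\dv(p\Theta)-\E[k(y-x_t)\nabla V(x_t)]-\int k(y-x)\,\mathbf n(x)\,\beta_t(dx).
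\end{equation}

\emph{(2) The second derivative.} Put $w(t)=\frac12W_2^2(p_t,\nu)$, and let $T$
be the Brenier map from $p_t$ to $\nu$. Moving $y$ along the flow of $u$ while
keeping its partner $T(y)$ fixed gives an upper bound on $w$ that is tight at
$t$ and has bounded second derivative. Hence $w$ is semiconcave, $w'(0+)\le0$
because $u_0=0$, and for almost every $t$,
\[
w''(t)\le\int\bigl(|u|^2+a\cdot(y-T(y))\bigr)\,p_t .
\]
We bound the three contributions from \eqref{eq:momentum}. Write $\beta(t)$ for
the integral of $d_i$ against $\beta_t$, where $i$ is the facet hit.

As $\E\zeta=0$ and $T$ takes values in the support of $\nu$, the last
contribution is at most $-\beta(t)$. By convexity, the second is
$-\E[\nabla V(x_t)\cdot(x_t-T(y_t))]\le\E_\nu V-\E V(x_t)$. For the first, we
integrate by parts. The distributional derivative of $T$ dominates its pointwise
derivative $\nabla T\succeq0$, so this contribution is at most
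\[
\E\,[\tr\Theta-\tr(\Theta\nabla T)]
\le\E\,[\tr\Theta-n-\log\det\Theta-\log\det\nabla T].
\]
The Monge--Amp\`ere equation gives $\E\log\det\nabla T=\ent\nu-\ent p_t$. Also,
$|u|^2+\tr\Theta-n-\log\det\Theta\le2\,\KL(\law(v_t\mid y_t)\mm\gamma)$, and the
expectation of the right side is at most $2(H_0-H_t)$ by \eqref{eq:energy}.
Therefore
\[
w''(t)\le2H_0-3H_t+\KL(\nu\mm\mu)-\beta(t)+(\ent p_t-\ent\rho_t).
\]

\emph{(3) Integration.} Since $w$ is bounded and semiconcave with $w'(0+)\le0$,
two integrations by parts give $\E w(\tau)\le w(0)+\sigma^2\E w''(\tau)$. Let
$\eta\to0$. The entropy difference tends to zero boundedly, because $\rho_t$ is
bounded with compact support. Each velocity jump is at least the new normal
speed, whose mean exceeds $1$, so $\sigma\,\E\beta(\tau)\ge\E\sum_jd_{i_j}$.
Finally, $\rho P=\E\rho_\tau$, and both $W_2^2$ and $\KL$ are convex under
mixtures.
\end{proof}

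\begin{proof}[Proof of Theorem~\ref{thm:billiard}]
Monotonicity follows from \eqref{eq:energy}. Let
$\mathcal L(\rho)=W_2^2(\rho,\mu)/2\sigma^2+2\,\KL(\rho\mm\mu)$, which lies
between $2\,\KL$ and $3\,\KL$ by (F4). Lemma~\ref{lem:evi} with $\nu=\mu$ gives
$\frac43\mathcal L(\rho P)\le\mathcal L(\rho)$, proving (a). For (b), take
$\nu=\mu|_S$ and use
$W_2^2(\rho,\nu)\le4\sigma^2(\KL(\rho\mm\mu)+\KL(\nu\mm\mu))$.
\end{proof}

\paragraph{Complexity of a step.}
We run the billiard in metrics $|x|_M^2=x^\T M^{-1}x$, storing the Gram matrix
$G=AMA^\T$ and tracking the slacks $s=b-Ax$ and their velocities. Each slack is
an explicit sinusoid between collisions, so the next collision is found in time
$\OO(m)$. A collision with facet $i$ adds a multiple of the $i$-th column of $G$
to $\dot s$. Given a factorization of $G$, a step thus costs $\OO(m^2)$, plus
$\OO(m)$ per collision.

\section{Covariance from polylogarithmically many samples}\label{sec:cov}

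We prove Theorem~\ref{thm:cov}. We describe one round, in coordinates where
$\Sigma:=\cov\mu\succeq2I$. The Brascamp--Lieb inequality then gives
$S:=\nabla^2q\preceq I/2$. In this section the facet normals $\mathbf n_i$ are
unit vectors, and $s_i(x)$ is the signed distance to the $i$-th hyperplane,
positive inside $\K$. For a small constant $c_0$ and a large constant $C$, set
\[
\alpha=\frac{c_0}{\log m},\qquad\Lambda=C\log^2m,\qquad\ell=m^{-\omega/2},\qquad
\delta=\frac{\ell^2}{4\Lambda^4},\qquad d=\Bigl\lceil\frac{40}{\omega-2}\Bigr\rceil .
\]

\subsection{A random product of contractions}

\paragraph{Soft walls.}
Let $U(x)=\dist(x,\K)^2/2\ell^2$ and $\nu\propto e^{-q-U}$. The function $U$ is
convex with Lipschitz gradient. Almost everywhere $\nabla^2U=N(x)/\ell^2$, where
$N(x)$ is the orthogonal projection onto the normal space of the smallest face
containing the nearest point of $\K$ to $x$.

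\begin{lem}\label{lem:soft}
We have $\nu(\K^c)\lesssim n\ell$ and $\nu(\dist(\cdot,\K)>\Lambda\ell)\le m^{-20}$.
Moreover, $\mu\le2\nu$, and $\Sigma_\nu:=\cov\nu$ satisfies
$\Sigma/2\preceq\Sigma_\nu\preceq C\Sigma$.
\end{lem}

\begin{proof}
Put the mean of $\mu$ at $0$. By (F3), $\K+B_t\subset(1+t)\K$ and
$q(0)\le q(x)+n$ on $\K$. By convexity, $q((1+t)x)\ge q(x)-tn$ for $x\in\K$.
Hence $\int_{\K+B_t}e^{-q}\le e^{2nt}\int_\K e^{-q}$, and
\[
\nu(\dist(\cdot,\K)>t)\le\int_t^\infty(e^{2nu}-1)\,\frac u{\ell^2}\,e^{-u^2/2\ell^2}\,du .
\]
As $n\ell\le m^{1-\omega/2}$, the first two claims follow. Since $\mu=\nu|_\K$,
we get $\mu\le2\nu$ and $\Sigma\preceq2\Sigma_\nu$. Finally, the maximum of a
one-dimensional logconcave density is comparable to its inverse standard
deviation. Applying this to marginals of $\nu\ge\mu/2$ gives
$\Sigma_\nu\preceq C\Sigma$.
\end{proof}

\paragraph{The process.}
Attach to $x\sim\nu$ the variable $g\sim\mathcal N((I-S)x,I-S)$. Given $g$, the
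law of $x$ is proportional to $\exp(-\frac12|x-c_g|^2-U(x))$, where
$c_g=g-\nabla q(0)$. Start from this joint law with $Q=I$, and run five
independent Poisson clocks.
\begin{itemize}
\item {[Move, rate $1/\delta$]} Draw $y\sim\mathcal N(x,\delta I)$ and then
$z\sim\mathcal N(\frac{y+\delta c_g}{1+\delta},\frac\delta{1+\delta}I)$. Set
$x\gets z$ with probability $\min(1,e^{U(x)-U(z)})$.
\item {[Project, rate $1/\ell^2$]} $Q\gets Q\,(I-N(x))$.
\item {[Refresh, rate $1$]} Redraw $g$ given $x$.
\item {[Shrink, rate $1$]} $Q\gets Q\,(I-S)$.
\item {[Stop, rate $\alpha$]} Output $Q$.
\end{itemize}
Moves and refreshes are reversible, so $(x,g)$ is stationary. Always
$\|Q\|\le1$. We will estimate $R:=\E Q/\alpha$.

\paragraph{Regular trajectories.}
Refreshes and shrinks cut the sequence of events into \emph{segments}. A
\emph{window} is a block of consecutive events within a segment. For a set $J$
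of facets, let $E_J$ be the span of their normals and $\K_J$ the polyhedron they
define. A \emph{basis} for $(z,J)$ is a minimal $I\subset J$ such that $z$ has
the same nearest point in $\K_I$ and in $\K_J$. The normals of a basis are
linearly independent, and its constraints are tight at that point. For almost
every $z$, a basis for $(z,[m])$ spans the range of $N(z)$.

\begin{lem}\label{lem:regular}
With probability at least $1-m^{-10}$, there are $\Ot(1/\delta)$ events and
$\Ot(1)$ segments, and the following hold.
\begin{enumerate}
\item[(i)] For $|I|\le d+1$, all states and proposals in a window of $k$ events
have $E_I$-components within $\Lambda\sqrt{k\delta}$ of that of its first state.
\item[(ii)] Every state or proposal $z$ has $\dist(z,\K)\le2\Lambda\ell$, and
for every $J$, all bases for $(z,J)$ have size at most $d$.
\item[(iii)] In every move, $U(z)\le U(x)+1$.
\end{enumerate}
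The same probability bound holds for (iii) in a single stationary move.
\end{lem}

\begin{proof}
The counts are geometric. Condition on the clocks, which are independent of
everything else. We may assume there are at most $m^3$ events.

Fix a unit vector $e$. Under any density $e^{-W}$ with $\beta$-Lipschitz
$\nabla W$, the variable $\partial_eW$ is $\beta$-subgaussian, as one sees by
integrating $e^{-W(x-te)}$. Apply this given $g$, where
$\nabla W=x-c_g+\nabla U$. Since $\ell\,|\nabla U|=\dist(x,\K)/\ell$ is
subgaussian by the proof of Lemma~\ref{lem:soft}, we get
$\|e\cdot(x-c_g)\|_{L^p}\lesssim\sqrt p/\ell$. Thus
$\|e\cdot(z-x)\|_{L^p}\lesssim\sqrt{p\delta}$ in a move.

Now use the forward--backward decomposition of \cite{LZ88}. If $b(x)$ is the
mean increment of $e\cdot x$ in a move, reversibility gives
\[
2\,e\cdot(x_k-x_0)=M_k-M_k'+b(x_0)-b(x_k),
\]
where $M_k$ and $M_k'$ are sums of $k$ forward and backward martingale
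differences. By Burkholder's inequality,
$\|e\cdot(x_k-x_0)\|_{L^p}\lesssim p^2\sqrt{k\delta}$. Taking $p\asymp\log m$
and a union bound proves (i).

By Lemma~\ref{lem:soft}, we may assume all states are within $\Lambda\ell$ of
$\K$. As $\Sigma_\nu\succeq I$, the $(d+1)$-dimensional marginals of $\nu$ have
bounded density. So, except with probability $m^3(Cm\Lambda\ell)^{d+1}\le m^{-11}$,
no state is within $3\Lambda\ell$ of the intersection of $d+1$ hyperplanes with
independent normals.

Let $z'$ lie between a state $x$ and its proposal, with
$\dist(z',\K)\le2\Lambda\ell$. By (i) and the last paragraph, every basis at
$z'$ has size at most $d$. For a basis $I$ for $(z',[m])$, (i) gives
\[
\dist(z',\K)=\dist(z',\K_I)\le\dist(x,\K)+\Lambda\sqrt\delta<2\Lambda\ell .
\]
By continuity this holds all the way to the proposal. This proves (ii), and
also $U(z)-U(x)\le2\Lambda\ell\cdot\Lambda\sqrt\delta/\ell^2=1$.
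\end{proof}

\subsection{Comparison with the covariance}

\begin{lem}\label{lem:twosided}
With constants independent of $c_0$,
\[
\frac{\Sigma}{4+C\alpha\|\Sigma\|\log m}\preceq R\preceq C\Sigma .
\]
\end{lem}

\begin{proof}
Let $P_1$ and $P_2$ be the kernels of a move and a refresh. On vector fields
$w(x,g)$, define the self-adjoint operator
\[
\mathcal A=\alpha+\delta^{-1}(1-P_1)+(1-P_2)+\nabla^2W,\qquad W=q+U .
\]
Conditioning on the first event shows that
$w_\theta=\alpha^{-1}\E[Q\theta\mid x_0,g_0]$ solves $\mathcal Aw_\theta=\theta$.
Hence $R$ is symmetric, and
\begin{equation}\label{eq:var}
\theta^\T R\theta=\langle w_\theta,\mathcal Aw_\theta\rangle
=\max_w\bigl\{2\theta\cdot\E w-\langle w,\mathcal Aw\rangle\bigr\}.
\end{equation}
For fields depending on $x$ only, let
$\mathcal E(w)=\E_\nu[\|\nabla w\|_F^2+w^\T\nabla^2W\,w]$. We recall the
Helffer--Sj\"ostrand formula in the form
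\begin{equation}\label{eq:hs}
\inf\{\mathcal E(w):\E_\nu w=\eta\}=\eta^\T\Sigma_\nu^{-1}\eta .
\end{equation}
Indeed, $f=w\cdot\nabla W-\dv w$ satisfies $\E f=0$, $\E[fx]=\E w$ and
$\E f^2=\E[\tr((\nabla w)^2)+w^\T\nabla^2W\,w]\le\mathcal E(w)$, which gives
``$\ge$''. For gradient fields the last inequality is an equality, and the
resulting $f$ are dense among mean-zero functions in $L^2(\nu)$
\cite[Lemma 3]{CFM04}. Approximating $\eta^\T\Sigma_\nu^{-1}(x-\E x)$ gives
``$\le$''.

\emph{(1) Lower bound.} Let $w=w(x)$. Given $(y,g)$, a move is reversible for
the conditional law of $x$, which is $\delta^{-1}$-strongly logconcave. Hence
$\langle w,(1-P_1)w\rangle\le2\,\E\var(w\mid y,g)\le2\delta\,\E\|\nabla w\|_F^2$.
With $\cpi=\cpi(\nu)\ge\|\Sigma_\nu\|$, the Poincar\'e inequality and
\eqref{eq:hs} give $\E|w|^2\le2\cpi\,\mathcal E(w)$. So
$\langle w,\mathcal Aw\rangle\le(2+2\alpha\cpi)\,\mathcal E(w)$. By
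\eqref{eq:var} and \eqref{eq:hs}, $R\succeq\Sigma_\nu/(2+2\alpha\cpi)$. Now use
(F1) and Lemma~\ref{lem:soft}.

\emph{(2) Upper bound.} Let $|\theta|=1$ and $w=w_\theta$, so $|w|\le1/\alpha$. Set
\[
F=\E[w\mid y,g],\quad\bar w=\E[w\mid x],\quad\tilde w=\E[F\mid x],\quad
e_1=\delta^{-1}\E|w-F|^2,\quad e_2=\E|w-\bar w|^2 .
\]
Then $e_2=\langle w,(1-P_2)w\rangle$. To bound $e_1$, let
$Z=\E[e^{-U(z)}\mid y,g]$, and let $x'$ be a conditionally independent copy of
$x$ given $(y,g)$. We have
\[
\langle w,(1-P_1)w\rangle
=\tfrac12\,\E\bigl[|w(x,g)-w(x',g)|^2\,Z\min(e^{U(x)},e^{U(x')})\bigr].
\]
If $Ze^{U(x)}<1/2e$, then $U(z)>U(x)+1$ with conditional probability at least
$1/2$. By Lemma~\ref{lem:regular}(iii), this event has probability at most
$2m^{-10}$. Therefore $e_1\lesssim\delta^{-1}\langle w,(1-P_1)w\rangle+1$.

Differentiating the Gaussian kernels of $y$ and $g$, and subtracting terms of
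mean zero,
\[
\nabla\tilde w=\delta^{-1}\E[(F-w)(y-x)^\T\mid x]+\E[(F-\bar w)(g-(I-S)x)^\T\mid x].
\]
Bessel's inequality gives $\E\|\nabla\tilde w\|_F^2\lesssim e_1+e_2$. Since
$\E|\tilde w-\bar w|^2\le\delta e_1$ and $\nabla^2W\preceq I/\delta$, we also
have $\E\,\tilde w^\T\nabla^2W\tilde w\le2\,\E\,w^\T\nabla^2Ww+2e_1$. Thus
$\mathcal E(\tilde w)\lesssim\theta^\T R\theta+1$. As $\E\tilde w=R\theta$,
Cauchy--Schwarz and \eqref{eq:hs} give
\[
(\theta^\T R\theta)^2\le\theta^\T\Sigma_\nu\theta\cdot\mathcal E(\tilde w)
\lesssim\theta^\T\Sigma\theta\,(\theta^\T R\theta+1).
\]
The claim follows because $\Sigma\succeq I$.
\end{proof}

\subsection{Complexity of one trajectory}

\begin{lem}\label{lem:simulate}
The matrix $Q$ can be simulated so that, on the event of
Lemma~\ref{lem:regular}, the result is exact and the expected time is
$\Ot(m^\omega)$.
\end{lem}

\begin{proof}
The $\Ot(1)$ refreshes and shrinks are performed directly. Split each segment
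dyadically into windows.

\emph{(1) Pruning.} Consider a window at the level of $k$ events, with first
state $x$, and put $r=\Lambda\sqrt{k\delta}+2\Lambda\ell$. It inherits a list of
facets from its parent, and the root inherits $[m]$. Go through the list and
delete $j$ if $\{s_j\ge0\}$ contains either $B_r(x)$, or $B_r(x)\cap\{s_i\ge0\}$
for some other $i$ still in the list. Call the resulting list $J$.

Each test involves only the $E_{\{i,j\}}$-component. Let $z$ be a state or
proposal in the window. By Lemma~\ref{lem:regular}(i)--(ii), its nearest point
in the polyhedron of any list has this component within $r$ of that of $x$.
So after a deletion, the nearest point still satisfies $s_j\ge0$ and is
unchanged. Hence $\K_J$ may replace $\K$ throughout the window.

\emph{(2) Few pairs survive.} We claim that for $i\ne j$, the survival of both
implies an event for $x\sim\nu$ of probability $\OO(r^2)$. We may assume $r\le c$.
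Survival implies $|s_i(x)|,|s_j(x)|\le r$.

Suppose $\mathbf n_i\cdot\mathbf n_j\ge0$. Neither facet removes the other, so
$s_i-s_j$ changes sign in $B_r(x)$, and $x$ is within $r$ of the hyperplane
$\{s_i=s_j\}$. Also, $x$ is within $2r$ of the orthogonal hyperplane
$\{s_i+s_j=0\}$. So a planar component of $x$ lies in a fixed rectangle of area
$\OO(r^2)$. Planar marginals of $\nu$ have bounded density, which proves the
claim in this case.

Suppose $\mathbf n_i\cdot\mathbf n_j<0$. Let $\lambda$ be the smaller eigenvalue
of the covariance of $(s_i,s_j)$ under $\nu$; the larger one is at least $1$. If
$\lambda\ge1$, this pair has bounded density. Otherwise the unit eigenvector
$(a,b)$ for $\lambda$ can be taken with $a,b>0$, because $ab\le0$ implies
$|a\mathbf n_i+b\mathbf n_j|\ge1$. By (F3) and Lemma~\ref{lem:soft},
$\E_\nu s_i,\E_\nu s_j\ge1/2$, so $as_i+bs_j$ has mean at least $1/2$ and
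variance $\lambda$. By (F3), the density on $[-r,r]^2$ is at most
$C\lambda^{-1/2}e^{-c/\sqrt\lambda}\lesssim1$. If $\lambda=0$, that square has
probability zero. The claim follows.

There are $\Ot(1/k\delta)$ windows at this level, and $r^2=\Ot(k\delta)$.
Summing over all levels,
\begin{equation}\label{eq:pairs}
\E\sum_{\text{windows}}|J|\,(|J|-1)=\Ot(m^2).
\end{equation}

\emph{(3) Recursion.} Within a window, acceptances and projections depend only
on the $E_J$-component of the state. In $E_J^\perp$, each accepted move is an
isotropic Gaussian autoregressive step with independent noise, and any number of
these steps can be drawn at once.

A window receives the state, $c_g$ and the inherited normals in an orthonormal
basis of its parent's span. It prunes the list, computes an orthonormal basis of
$E_J$, and calls its two halves in order. They return the final $E_J$-component,
their matrix products (which are the identity on $E_J^\perp$), and the number of
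accepted moves. The window multiplies the products, draws the remaining
components of its parent's span, and converts back. If the inherited list has
size $j$, all this costs $\OO(1+j^\omega)$.

At a leaf we need nearest points in $\K_J$, with their bases. By
Lemma~\ref{lem:regular}(ii), this is an LP-type problem of combinatorial
dimension at most $d$. It takes $\OO(1+|J|)$ primitive operations in expectation
\cite{MSW96}, and so time $\OO(1+|J|^2)$. Since
$j^\omega\lesssim1+m^{\omega-2}j(j-1)$, \eqref{eq:pairs} bounds the total by
$\Ot(1/\delta+m^\omega)=\Ot(m^\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
Start the simulation from a sample of $\mu$ in place of $\nu$. Output $0$ if it
runs longer than $C/\alpha$ times the bound of Lemma~\ref{lem:simulate}. The
output is always a contraction. It can be coupled to equal $Q$ except with
probability $\OO(n\ell)+m^{-10}+\alpha/C\le\alpha/4$. Average
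$\polylog(m\kappa/\eps)$ independent outputs, symmetrize, and divide by
$\alpha$. By the matrix Hoeffding inequality \cite{Tro12}, the result
$\widehat R$ satisfies $\|\widehat R-R\|\le1$ with high probability.

By Lemma~\ref{lem:twosided}, $R\preceq\widehat R+I\preceq C_1\Sigma$. Change
coordinates so that $(\widehat R+I)/2C_1$ becomes the identity. The new
covariance $\Sigma'$ again satisfies $\Sigma'\succeq2I$, and for small $c_0$,
\[
\|\Sigma'\|\le2C_1(4+Cc_0\|\Sigma\|)\le8C_1+\|\Sigma\|/2 .
\]
An initial scaling gives $2I\preceq\Sigma\preceq2\kappa^2I$. After
$\OO(\log2\kappa)$ rounds with fresh samples, $2I\preceq\Sigma\preceq17C_1I$.
\end{proof}

\section{Sampling from a coarse location}\label{sec:coarse}

We prove Theorem~\ref{thm:coarse}. Write the slacks as $s_i(x)=1-a_i\cdot x$,
where $|a_i|\le1$. Let $\Lambda=C\log(m/\eps)$ and $\sigma^2=\Lambda^4H$. In this
section we discard events of probability $e^{-c\Lambda}$. Halting the algorithm
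after $(m/\eps)^{\OO(1)}$ operations makes their contribution to the expected
time negligible.

\subsection{Algorithm}

Start with $c_0=0$ and $M_0=I+\sum_ppp^\T$, where the sum is over the given
points. In round $k$, let
\[
q_k(x)=|x-c_k|_{M_k}^2/2\sigma^2,\qquad\mu_k\propto e^{-q_k}\pi ,
\]
and let $\bar x_k$ be the mean of $\mu_k$, with $\bar x_{-1}=0$.
\begin{itemize}
\item Compute $\widehat\Sigma_k$ for $\mu_k$ by Theorem~\ref{thm:cov}.
\item Draw independent $x_k,c_{k+1}\sim\mu_k$, and set
$M_{k+1}=M_k+\widehat\Sigma_k+x_kx_k^\T$.
\item After $\OO(\log m)$ rounds, draw a pilot $x'\sim\mu_k$. Then draw
$x\sim\mu_k$ until one is accepted, with acceptance probability
$\min(1,e^{q_k(x)-q_k(x')-1})$.
\end{itemize}
All samples are produced by the thermal billiard in the metric of $M_k$.

Theorem~\ref{thm:cov} applies with $\kappa=m^{\OO(1)}$. Indeed, $q_k$ is
$m^{\OO(1)}$-Lipschitz on $\K$. So for a unit vector $e$ and $t=m^{-C}$, each of
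the maps $x\mapsto(1-t)x\pm te$ changes $\mu_k$ by at most $0.1$ in total
variation. The two images are translates by $2te$, so the variance along $e$ is
$\Omega(t^2)$.

\subsection{Analysis}

Since $\cov\mu_k\preceq M_{k+1}$, (F2) gives
\begin{equation}\label{eq:centers}
|c_{k+1}-\bar x_k|_{M_{k+1}}\le\Lambda\sqrt n,\qquad
|\bar x_k|_{M_{k+1}}\le1+|\bar x_k-x_k|_{M_{k+1}}\le\Lambda\sqrt n .
\end{equation}

\begin{lem}[Cost of a sample]\label{lem:cost}
After $\OO(m^\omega)$ preprocessing, $\mu_k$ can be sampled to total variation
error $e^{-\Lambda}$ in expected time $\Ot(m^2\sigma)$.
\end{lem}

\begin{proof}
Let $z$ be half the average of the given points and of all $x_j,\bar x_j$ with
$j<k$. Then $B_{1/2}(z)\subset\K$. For each averaged point $p$, we have
$|a_i\cdot p|\le1+s_i(p)\lesssim\Lambda s_i(z)$. By (F3),
$(a_i^\T\widehat\Sigma_ja_i)^{1/2}\lesssim s_i(\bar x_j)$. Hence
$(a_i^\T M_ka_i)^{1/2}\lesssim\Lambda^2s_i(z)$. On $S=B_{1/4}(z)$ we have
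$s_i\ge s_i(z)/2$, so $S$ has $M_k$-distance $\Omega(\Lambda^{-2})$ from every
hyperplane.

By \eqref{eq:centers}, $q_k=\Ot(n)$ on $S$ and on $B_1(0)$. Both sets have
$\pi$-measure $e^{-\Ot(n)}$. Start from the uniform distribution on $B_1(0)$ and
apply Theorem~\ref{thm:billiard}. Then $\OO(\Lambda)$ steps suffice, each with
$\Ot(n\sigma)$ collisions in expectation. The point $z$ is used only in the
analysis.
\end{proof}

In coordinates where $M_k=I$, let $P_k$ project onto the eigenspaces of
$\E_\pi(y-\bar x_{k-1})^{\otimes2}$ with eigenvalue at least $L^2$, where $L$ is
a large constant. Define
\[
D_k=\|P_k(y-\bar x_{k-1})\|_{L^2(\pi)}\ \ge\ L\sqrt{\operatorname{rank}P_k}.
\]

\begin{lem}[Contraction]\label{lem:contract}
$D_{k+1}\le D_k/2$.
\end{lem}

\begin{proof}
Let
\[
\Gamma_k=-\log\E_\pi e^{-q_k}=\min_\rho\{\KL(\rho\mm\pi)+\E_\rho q_k\},
\]
where the minimum is attained at $\mu_k$. On $B_H(p)$ we have
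$q_0\le(1+H)^2/2\sigma^2\le H$, so $\Gamma_0\le2H$. Taking $\rho=\mu_k$ and using
\eqref{eq:centers} gives $\Gamma_{k+1}\le\Gamma_k+\Lambda^2n/\sigma^2$. As
$n\le H^2$, it follows that $\E_{\mu_k}q_k\le\Gamma_k\le3H$ in all rounds.

\emph{(1) Moving toward $\pi$ is cheap.} Drop the index $k$ and take $M=I$.
Split $q=q'+q''$, with $q'=|P(x-c)|^2/2\sigma^2$ and $q''=f^2/2\sigma^2$, where
$f=|(I-P)(x-c)|$. The marginal of $\pi$ on $\ker P$ has Poincar\'e constant
$\OO(L^2\log m)$, and $\bar f:=\|f\|_{L^2(\pi)}\le2\Lambda\sqrt n$. We have
$\E_\pi q''-q''\le\bar f\sigma^{-2}(\bar f-f)$ and
$\bar f\sigma^{-2}\le2\Lambda^{-3}$. So (F1) gives
\begin{equation}\label{eq:mgf}
\log\E_\pi e^{t(\E_\pi q''-q'')}\le1\qquad\text{for }0\le t\le2 .
\end{equation}
By the entropy inequality, $\E_\pi q''-\E_\mu q''\le\KL(\mu\mm\pi)+1$.

For the other part, $a:=\|P(x-c)\|_{L^2(\mu)}\le\sigma\sqrt{6H}$. Given the
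earlier rounds, $c$ is independent of $P$. So (F2) gives
$b:=\|P(y-c)\|_{L^2(\pi)}\le D+\Lambda\sqrt{\operatorname{rank}P}\le2\Lambda D$.

Couple $x\sim\mu$ and $y\sim\pi$ by the Brenier map, and let $\mu_\theta$ be the
law of $x_\theta=(1-\theta)x+\theta y$. By (F5),
$\KL(\mu_\theta\mm\pi)\le(1-\theta)\KL(\mu\mm\pi)$. Using convexity for $q''$
and the triangle inequality for $q'$,
\begin{align}
\KL(\mu_\theta\mm\mu)
&=\KL(\mu_\theta\mm\pi)-\KL(\mu\mm\pi)+\E q(x_\theta)-\E q(x)\notag\\
&\le1+\frac{\theta ab}{\sigma^2}+\frac{\theta^2b^2}{2\sigma^2}.\label{eq:cheap}
\end{align}

\emph{(2) Uncovered directions make it expensive.} Suppose $D_{k+1}>D/2$. Put
$j=\operatorname{rank}P_{k+1}\ge1$ and $\theta=L\sqrt j/D_{k+1}\le1$. Then
$\theta b\le4\Lambda L\sqrt j$. As $\sqrt j\le H$, \eqref{eq:cheap} is at most
$1+L\sqrt j\,(10/\Lambda+8L/\Lambda^2)$.

Now use coordinates where $M_{k+1}=I$ and $\bar x_k=0$, so that $\cov\mu\preceq I$.
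By Borell's inequality, $\theta\,|P_{k+1}y|\ge L\sqrt j/2$ with probability at
least $c$. By Chebyshev's inequality, $|P_{k+1}x|\le L\sqrt j/4$ except with
probability $16/L^2$. Hence the set $\{|P_{k+1}\cdot|\ge L\sqrt j/4\}$ has
$\mu_\theta$-measure at least $c/2$. By Paouris' inequality, its $\mu$-measure is
$e^{-\Omega(L\sqrt j)}$. So $\KL(\mu_\theta\mm\mu)\ge c'L\sqrt j-1$. This is a
contradiction once $L$, and then $\Lambda$, are large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
We have $D_0\le34m$, and a nonzero $D_k$ is at least $L$. So $D_k=0$ after
$\OO(\log m)$ rounds, and then $q_k=q''$. By (F1), $|q_k-\E_\pi q_k|\le1/4$
outside a set of $\pi$-measure $e^{-2\Lambda}$. By \eqref{eq:mgf} with $t=2$ and
Cauchy--Schwarz, this set has $\mu_k$-measure $\OO(e^{-\Lambda})$. When $x$ and
$x'$ avoid it, the acceptance probability is at least $e^{-3/2}$ and is
proportional to $e^{q_k(x)}$. The output is therefore within $\eps$ of $\pi$.
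We use $\Ot(1)$ samples in all, so Lemma~\ref{lem:cost} and
Theorem~\ref{thm:cov} give the running time.
\end{proof}

\section{Extension to arbitrary polytopes}\label{sec:general}

By Lemma~\ref{lem:center} in the appendix, one linear program and an affine map
reduce us to the case
\begin{equation}\label{eq:normal}
s(x)=\mathbf 1-Ax,\qquad A^\T A=I,\qquad\sum_is_i(x)\le33m\ \text{ on }\K .
\end{equation}
Then $B_1(0)\subset\K\subset B_{34m}(0)$. From now on we identify a point with
its slack vector, and write $x_i$ for $s_i(x)$. A \emph{$t$-cell} is the part of
$\K$ where $\lfloor x_i/t\rfloor$ takes a prescribed value for every $i$. By
\eqref{eq:normal}, there are at most $(m+1)^{33m/t}$ nonempty $t$-cells, each of
diameter at most $\sqrt{66mt}$.

We construct an \emph{epoch}, a procedure that lowers a bound $H$ on the
relative entropy to $H/2$.

\subsection{Algorithm}

\paragraph{Choice of parameters.}
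Let $m^{4/5}\log^2m\le H\le m\log34m$. For a small constant $c_0$, set
\[
N=\lceil m^{2/5}\rceil,\qquad\lambda=c_0H/m,\qquad\Delta=\lambda N,\qquad
J=\lceil m^{0.15}\rceil .
\]
For large $m$,
\begin{equation}\label{eq:params}
\Delta\ge m^{1/5},\quad m\Delta=c_0NH,\quad\lambda\Delta\ge\log^3m,\quad
\frac m\Delta\le\frac H{\log^3m},\quad\frac H{\Delta^2}\le N .
\end{equation}

Each facet has a scale $h_i\in\{1,2,4,\dots\}$. On $\R^m$, let
$\langle u,u'\rangle_h=\sum_iu_iu_i'/h_i^2$, with norm $|\cdot|_h$. Let
$\gamma_{x,h}$ be the standard Gaussian for this metric on the affine hull of
$\K$, centered at $x$. Its $i$-th coordinate has standard deviation at most
$h_i$. Put
\[
\ell_h(x)=\lambda\sum_i\frac{x_i}{h_i},\qquad
F_h(x,y)=\ell_h(x)+\tfrac12|x-y|_h^2,\qquad
\mu_{y,h}\propto e^{-F_h(\cdot,y)}\ind_\K .
\]
Note that $0\le\ell_h\le33c_0H$ on $\K$. To \emph{resample} $x$ means to run
$C\log m$ billiard steps for $\mu_{y,h}$, with $\sigma=1$, from the current $x$.
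To \emph{relax at level $t$} means to double each $h_i$ until $x_i\le th_i$.

\paragraph{An epoch.}
Given $x$, set $h=\mathbf 1$, relax at level $\Delta/8$, and draw
$y\sim\gamma_{x,h}$. Repeat the following round until $N$ rounds have been
accepted.
\begin{enumerate}
\item Resample $x$. Let $o\ge1$ be the least power of two with
$x_i\le o\Delta h_i$ for all $i$.
\item Resample $x$ again.
\item With probability $1/o$, \emph{accept} the round and redraw $y\sim\gamma_{x,h}$.
\item Relax at level $\Delta$. In every $J$-th accepted round, called a
\emph{batch}, use level $\Delta/8$ instead.
\end{enumerate}
Output the point $x$ of a uniformly random accepted round. Batches serve only to
make the matrix updates cheap.

\subsection{Analysis}

Assume that the input has relative entropy at most $H$ with respect to $\pi$.
Let $\G$ record the discrete history so far: all values of $o$ and $h$, and all
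acceptances. We analyze an \emph{ideal} epoch. In it, each resampling ends with
an optimal coupling that makes $\law(x\mid y,\G)$ exactly $\mu_{y,h}$. The proof
of Theorem~\ref{thm:main} removes these corrections.

Subscripts $t$ refer to rounds. Let $\G_t$ be the history just before the
acceptance coin of round $t$. At that moment, put
\[
D_t=\E\bigl[\KL(\law(y\mid x,\G_t)\mm\gamma_{x,h})\bigm|\G_t\bigr].
\]
Let $\kappa_t$ be the sum of $\KL(\law(x\mid y,\G)\mm\mu_{y,h})$ at the start of
the two resamplings. Let $k_t$ be the number of scales changed in step 4, and
let $\phi_t$ be the resulting decrease of $F_h(x,y)$.

\paragraph{Typical behavior.}
By (F4), the $i$-th coordinate of a draw from $\gamma_{x,h}$ or $\mu_{y,h}$ is
within $m^{0.01}h_i$ of its mean, except with probability
$\exp(-m^{\Omega(1)})$. Likewise, the noise of $\gamma_{x,h}$ has squared norm at
most $2m$. All quantities below, including the number of rounds, have
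polynomially bounded moments. We may therefore ignore the exceptional events.
Since $y$ is always drawn around a point at which the scales are then relaxed,
\eqref{eq:normal} shows that between rounds,
\begin{equation}\label{eq:y}
-\Delta h_i\le y_i\le2\Delta h_i,\qquad|y|_h^2\lesssim m\Delta .
\end{equation}
The two samples in a round differ by at most $\Delta h_i/2$ in coordinate $i$.
So after step 2,
\begin{equation}\label{eq:x}
x_i\le2o\Delta h_i,\qquad|x|_h^2\lesssim o\,m\Delta .
\end{equation}
Conditionally on $\G_t$, (F4) also gives
\begin{equation}\label{eq:score}
\E\,\bigl|\E[y-x\mid x]\bigr|_h^2\le2D_t,\qquad\E|y-x|_h^2\lesssim m+D_t .
\end{equation}

\begin{lem}[Entropy budget]\label{lem:budget}
We have
\[
\E\sum_t\Bigl(\kappa_t+\frac{D_t}{o_t}+\phi_t\Bigr)\lesssim H,\qquad
\E\sum_to_t\lesssim N,\qquad\E\sum_tk_t\lesssim\frac H{\lambda\Delta}.
\]
At every step, $\E\,\KL(\law(x\mid\G)\mm\pi)\le3H$, and in every round
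$\E D_t\le3H$.
\end{lem}

\begin{proof}
Let $\Pi_h(dx,dy)=e^{-\ell_h(x)}\pi(dx)\,\gamma_{x,h}(dy)$, a measure of mass at
most $1$. We track the potential
\[
\Psi=\E\,\KL(\law(x,y\mid\G)\mm\Pi_h).
\]
By the chain rule, it dominates both $\E\,\KL(\law(x\mid\G)\mm\pi)\ge0$ and
$\E D_t$. Adding a discrete variable to $\G$ raises $\Psi$ by at most its Shannon
entropy. Initially $\OO(m/\Delta)$ scales exceed $1$, so
$\Psi\le H+33c_0H+\OO(m\log m/\Delta)\le2H$.

In round $t$, the resamplings lower $\Psi$ by $\E\kappa_t$, and step 3 lowers it
by $\E[D_t/o_t]$. Recording $o_t$, the coin and the new scales raises it by
$\OO((1+\E k_t)\log m)$. Replacing $\Pi_h$ by its new version lowers it by
$\E\phi_t$, apart from the change in the Gaussian normalization, which is
$\OO(\E k_t\log m)$.

A changed scale satisfies $x_i\ge\Delta h_i/16$ for the new $h_i$, so
$\phi_t\ge k_t\lambda\Delta/16$. By \eqref{eq:params}, half of $\phi_t$ pays for
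all the terms $\OO(k_t\log m)$. With $S=\E\sum_to_t$, we obtain
\[
\Psi+\E\sum_t\Bigl(\kappa_t+\frac{D_t}{o_t}+\frac{\phi_t}2\Bigr)\le2H+CS\log m ,
\]
where the sum runs over the rounds completed when $\Psi$ is evaluated.

It remains to bound $S$. Since $\E\sum_t1/o_t=N$, the rounds with $o_t\le4$
contribute at most $16N$. If $o_t\ge8$, the first sample has
$x_i>o_t\Delta h_i/2$ for some $i$. By \eqref{eq:y}, the second then has
$x_i-y_i\ge o_t\Delta h_i/8$. Under $\gamma_{x,h}$, such an $i$ exists with
probability at most $m\exp(-o_t^2\Delta^2/128)$. So $D_t\gtrsim o_t^2\Delta^2$,
that is, $o_t\lesssim\Delta^{-2}D_t/o_t$. Hence
$S\le16N+C(H+S\log m)/\Delta^2$, and \eqref{eq:params} gives $S\lesssim N$. All
claims follow, as $N\log m\ll H$.
\end{proof}

Below, $\pi_h\propto e^{-\ell_h}\pi$. Relative entropies with respect to $\pi_h$
and to $\pi$ differ by at most $33c_0H$.

\begin{lem}[Progress]\label{lem:progress}
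The output of the ideal epoch has relative entropy at most $H/2$ with respect to $\pi$.
\end{lem}

\begin{proof}
Let $\nu$ be uniform on a $\Delta$-cell of largest volume, so that
$\KL(\nu\mm\pi)\lesssim m\log m/\Delta=o(H)$. Let $x^*\in\R^m$ be the common
value of $\Delta\lfloor x/\Delta\rfloor$ on this cell. Then $x^*\ge0$,
$\|x^*\|_1\le33m$, and $|x-x^*|_h^2\le33m\Delta$ on the cell.

Let $\rho_t=\law(x\mid\G_t)$. Since $x$ has law $\mu_{y,h}$ given $y$, the ratio
$\rho_t/\pi_h$ is a mixture of the functions $\exp(-|x-y|_h^2/2)$. Thus
$\nabla\log(\rho_t/\pi_h)=\E[y-x\mid x,\G_t]$ in the $h$-metric. Apply (F5) with
the Brenier map $T$ from $\rho_t$ to $\nu$, and write
$x-T=(x-(T-x^*))-x^*$. By \eqref{eq:x} and \eqref{eq:score},
\[
\KL(\rho_t\mm\pi)\le Cc_0H+C\sqrt{D_t\,o_t\,m\Delta}
+\E[\langle x-y,x^*\rangle_h\mid\G_t].
\]
By convexity, the relative entropy of the output is at most
$N^{-1}\,\E\sum_t\KL(\rho_t\mm\pi)/o_t$. The first term contributes $Cc_0H$. By
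Cauchy--Schwarz and Lemma~\ref{lem:budget}, the second contributes
\[
\frac{C\sqrt{m\Delta}}N\,\E\sum_t\sqrt{D_t/o_t}
\lesssim\frac{\sqrt{m\Delta\cdot NH}}N=\sqrt{c_0}\,H .
\]

The third term telescopes. Let $y^t$ be the value of $y$ after round $t$, and
let $h^t$ be the scales used during that round. Since
$\E[y^t-y^{t-1}\mid x,y^{t-1},\G_t]=(x-y^{t-1})/o_t$, this term contributes
\[
\frac1N\sum_ix_i^*\ \E\sum_t\frac{y_i^t-y_i^{t-1}}{(h_i^t)^2}.
\]
Sum by parts. The two end terms are $\OO(\Delta)$ by \eqref{eq:y}. The other
terms are $y_i^t\,((h_i^t)^{-2}-(h_i^{t+1})^{-2})$, and they vanish unless $h_i$
changes. If $x_i\le\Delta h_i^t$, then $y_i^t\le2\Delta h_i^t$ whatever the coin
shows. If $x_i>\Delta h_i^t$, then $h_i$ changes whatever the coin shows. In that
case $y_i^t\le2\Delta h_i^t$ on rejection, and $y_i^t\le3o_t\Delta h_i^t$ on
acceptance, which has probability $1/o_t$. So each change contributes
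$\OO(\Delta/h_i^t)$ in expectation. The scale at least doubles at each change,
so the inner sum has expectation $\OO(\Delta)$.

The third term therefore contributes $\OO(m\Delta/N)=\OO(c_0H)$. The constants
do not depend on $c_0$, and a small $c_0$ completes the proof.
\end{proof}

\paragraph{Complexity bound.}
We count the cost of the first $\bar N=N\log^2m$ rounds. The polytope need not
contain a unit ball of the relaxed metric. Instead we treat separately each group of
facets relaxed together, using the region that the chain occupied when they were
relaxed.

\begin{lem}[Collisions]\label{lem:collisions}
The first $\bar N$ rounds have $\Ot(Nm)$ collisions in expectation.
\end{lem}

\begin{proof}
Suppose that from some time on, $\G$ determines a set $B\subset\K$ on which
$x_i\le\Delta h_i$ for all $i$. Fix $\eta>0$, and let $I$ be the set of facets
with $x_i\ge\eta h_i$ throughout $B$, for the current scales. We claim that the
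expected number of later collisions with $I$ is
\begin{equation}\label{eq:group}
\Ot\Bigl(\frac N\eta\Bigl(H+\E\log\frac1{\pi(B)}\Bigr)\Bigr).
\end{equation}

Condition on $\G_t$. Let $T$ be the Brenier map from $\rho_t$ to $\pi|_B$, and
put $x'=x+(T(x)-x)/N$. Then $x'$ lies in
$S=\{x\in\K:x_i\ge\eta h_i/N\text{ for }i\in I\}$, which is at distance at least
$\eta/N$ from the hyperplanes in $I$. By \eqref{eq:y} and \eqref{eq:score},
$\E|T(x)-x|_h^2\lesssim NH+D_t$.

The pairs $(x,y)$ and $(x',y)$ have the same $y$-marginal, and $x$ has law
$\mu_{y,h}$ given $y$. So $\E\log(1/\mu_{y,h}(S))$ is at most the increase in
relative entropy with respect to $\Pi_h$ on passing from the first pair to the
second. By (F5), the $x$-marginal accounts for at most
$N^{-1}(H+\log\frac1{\pi(B)})$ of this increase. As $x\mapsto x'$ is injective,
the conditional law of $y$ accounts for $\frac12\E[|y-x'|_h^2-|y-x|_h^2]$, which
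we bound by \eqref{eq:score}. Together,
\[
N\,\E\Bigl[\log\frac1{\mu_{y,h}(S)}\Bigm|\G_t\Bigr]
\lesssim\log\frac1{\pi(B)}+H+\sqrt{D_tNH}+D_t .
\]
The quantity $\mu_{y,h}(S)$ is the same for both resamplings of the round. By
Theorem~\ref{thm:billiard}, round $t$ therefore has
\[
\Ot\Bigl(\eta^{-1}\,\E\Bigl[N\kappa_t+\log\frac1{\pi(B)}+H+\sqrt{D_tNH}+D_t\Bigr]\Bigr)
\]
collisions with $I$ in expectation. Sum over $t\le\bar N$, using
Lemma~\ref{lem:budget} and
\[
\E\sum_t\sqrt{D_t}\le\Bigl(\E\sum_to_t\cdot\E\sum_t\frac{D_t}{o_t}\Bigr)^{1/2}
\lesssim\sqrt{NH}.
\]
This proves \eqref{eq:group}.

For the facets with $h_i=1$, let $B$ be the Euclidean ball of radius $1/2$
around the origin, on which all slacks lie in $[\frac12,\frac32]$. With
$\eta=1/2$, \eqref{eq:group} is $\Ot(Nm)$.

Every other facet was last changed in one of at most $\bar N+1$ relaxations. For
a relaxation that produced the scales $h'$, take $\eta=\Delta/16$ and
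\[
B=\{x\in\K:\ x_i\le\Delta h_i'\text{ for all }i,\ \
x_i\ge\Delta h_i'/16\text{ for all }i\text{ changed in it}\}.
\]
At that time $\law(x\mid\G)$ was supported on $B$, so
$\E\log(1/\pi(B))\le3H$ by Lemma~\ref{lem:budget}. All these groups together
contribute $\Ot(N^2H/\Delta)$, which is $\Ot(Nm)$ by \eqref{eq:params}.
\end{proof}

\begin{lem}[Matrix updates]\label{lem:updates}
The Gram matrix can be maintained during the first $\bar N$ rounds in expected
time $\Ot(m^{12/5})$.
\end{lem}

\begin{proof}
With $W=\operatorname{diag}(h_i^{-2})$, the Gram matrix is
$G=A(A^\T WA)^{-1}A^\T$, and $G=GWG$ supplies a factorization. We compute it
once in time $\OO(m^\omega)$. By the Woodbury identity, changing $k$ scales costs
one $k\times k$ inversion and $\OO(1)$ products of size at most
$m\times k\times m$.

By Lemma~\ref{lem:budget}, there are $\OO(m/\Delta)=\OO(m^{0.8})$ changes in
expectation. There are $\OO(m^{0.25})$ batches. Processing their changes in
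blocks of $m^{0.55}$ costs $\OO(m^{0.25+2.14})$ by (F6).

We next show that the other rounds make $\Ot(m^{0.55})$ changes in expectation.
Each scale changes $\OO(\log m)$ times, so it suffices to count the first change
of $h_i$ after each batch, treating the initialization as a batch. After the
batch $y_i\le\Delta h_i/4$, and at the change $x_i>\Delta h_i$.

If $y_i\le\Delta h_i/2$ at the change, then the quadratic part of $F_h$ adds
$\Omega(\Delta^2)$ to $\phi_t$. There are $\OO(H/\Delta^2)$ such changes in
expectation. Otherwise $y_i$ has risen by $\Delta h_i/4$ within $J$ accepted
rounds. Let $e_{t,i}=((x_i-y_i)/h_i-m^{0.01})_+$, evaluated before the coin. As
$Jm^{0.01}\ll\Delta$, these rounds have $\sum_te_{t,i}\ge\Delta/8$, and so
$\sum_te_{t,i}^2\gtrsim\Delta^2/J$. Coupling $y$ with $\gamma_{x,h}$ by (F4)
gives $\E[\sum_ie_{t,i}^2\mid\G_t]\le4D_t+1$. By Lemma~\ref{lem:budget}, there
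are $\OO(JH/\Delta^2)=\OO(JN)=\OO(m^{0.55})$ such changes in expectation.

We process these changes in blocks of $m^{0.17}$. By (F6), this costs
$\Ot((\bar N+m^{0.38})\,m^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from the uniform distribution on $B_1(0)$, whose relative entropy is at
most $m\log34m$. By Lemma~\ref{lem:progress}, $\OO(\log m)$ ideal epochs produce
a point $p$ with $\KL(\law p\mm\pi)\le m^{4/5}\log^2m$. Let $Z$ be the
$m^{1/5}$-cell containing $p$. By data processing and the bound on the number of
cells,
\[
\E\log\frac1{\pi(Z)}\le\KL(\law p\mm\pi)+33m^{4/5}\log(m+1).
\]
The cell has diameter $\OO(m^{3/5})$. By Markov's inequality, with probability
at least $0.9$ we have $\pi(B_{H'}(p))\ge e^{-H'}$ for $H'=Cm^{4/5}\log^2m$.

By Lemma~\ref{lem:budget}, with probability $1-o(1)$ no epoch has more than
$\bar N$ rounds. By the same lemma, Theorem~\ref{thm:billiard}(a) and Pinsker's
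inequality, each ideal correction changes $x$ with probability at most
$m^{-10}$. So the actual and ideal runs agree with probability $1-o(1)$.

Each round costs $\Ot(m^2)$ apart from collisions and matrix updates. By
Lemmas~\ref{lem:collisions} and \ref{lem:updates}, a run therefore ends within
$\Ot(Nm^2)=\Ot(m^{12/5})$ operations with probability at least $0.9$. If it does
not, we stop it and return the origin. A run succeeds with probability at least
$1/2$.

Perform $\OO(\log(2/\eps))$ independent runs, and pass all their outputs to
Theorem~\ref{thm:coarse}. This takes a further
$\Ot(m^\omega+m^2\sqrt{H'})=\Ot(m^{12/5})$ operations. For the covariance, draw
polylogarithmically many samples and apply Theorem~\ref{thm:cov} with $q=0$.
\end{proof}

\appendix
\section{Normalization by linear programming}

\begin{lem}\label{lem:center}
In expected time $m^{2.38}\polylog(mR/r)$ one can find an affine map after which
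\eqref{eq:normal} holds.
\end{lem}

\begin{proof}
Scale the rows of $A$ to unit length, discard the redundant constraints with
$b_i>R$, and let $u_i(x)=b_i-a_i\cdot x$. Define
$\varphi(u)=\min_t(\log t+u/t)$, where $t$ ranges over a geometric progression of
ratio $2$ from $t_0=r/64m$ to beyond $2R\sqrt n$. For $u\le2R\sqrt n$, the slopes
of $\varphi$ at $u$ are within a factor $2$ of $1/\max(u,t_0)$.

Maximizing $\sum_i\varphi(u_i(x))$ over $[-R,R]^n$ is a linear program of size
$\OO(m\log(mR/r))$. After rescaling to $r=1$, its data and variables are bounded
by a polynomial in $mR/r$. By \cite{CLS21}, a linear program of size $k$ is
solved to relative accuracy $\delta$ in expected time
$\OO(k^{2.38}\log(1/\delta))$. So we obtain $x_0$ within $1/8$ of the maximum.

Let $x\in\K$ and
\[
S=\sum_i\frac{(u_i(x)-u_i(x_0))_+}{\max(u_i(x_0),t_0)} .
\]
If $S\ge2$, move from $x_0$ a fraction $1/S$ of the way to $x$. The increasing
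terms of the objective gain at least $1/4$, and the others lose at most $4m/S$.
Hence $S\le32m$. For $x=0$ we have $u_i(x)\ge r$, which forces $u_i(x_0)\ge t_0$.
It follows that $\sum_iu_i(x)/u_i(x_0)\le33m$ on $\K$. Translate $x_0$ to the
origin, divide the $i$-th constraint by $u_i(x_0)$, and orthonormalize the
columns.
\end{proof}

\begin{thebibliography}{ADWXXZ25}\small
\bibitem[ADWXXZ25]{ADWXXZ25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, R.~Zhou. More asymmetry yields faster matrix multiplication. SODA, 2025.
\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil, M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[BGVV14]{BGVV14} S.~Brazitikos, A.~Giannopoulos, P.~Valettas, B.-H.~Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. AMS, 2014.
\bibitem[Bou26]{Bou26} N.~Bou-Rabee. Breaking resonance: square-root acceleration for Metropolis-adjusted randomized Hamiltonian Monte Carlo. arXiv:2611.32322.
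\bibitem[CCSW22]{CCSW22} Y.~Chen, S.~Chewi, A.~Salim, A.~Wibisono. Improved analysis for a proximal algorithm for sampling. COLT, 2022.
\bibitem[CFM04]{CFM04} D.~Cordero-Erausquin, M.~Fradelizi, B.~Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.}, 2004.
\bibitem[CFPT23]{CFPT23} A.~Chalkis, V.~Fisikopoulos, M.~Papachristou, E.~Tsigaridas. Truncated log-concave sampling for convex bodies with reflective Hamiltonian Monte Carlo. \emph{ACM Trans. Math. Softw.}, 2023.
\bibitem[CKMST11]{CKMST11} P.~Christiano, J.~Kelner, A.~Madry, D.~Spielman, S.-H.~Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. STOC, 2011.
\bibitem[CLS21]{CLS21} M.~Cohen, Y.~T.~Lee, Z.~Song. Solving linear programs in the current matrix multiplication time. \emph{J. ACM}, 2021.
\bibitem[Cop82]{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 1982.
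\bibitem[Cop97]{Cop97} D.~Coppersmith. Rectangular matrix multiplication revisited. \emph{J. Complexity}, 1997.
\bibitem[CV18]{CV18} B.~Cousins, S.~Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.}, 2018.
\bibitem[DFK91]{DFK91} M.~Dyer, A.~Frieze, R.~Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM}, 1991.
\bibitem[EL26]{EL26} A.~Eberle, F.~L\"orler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. 2026.
\bibitem[EV19]{EV19} A.~Ene, A.~Vladu. Improved convergence for $\ell_1$ and $\ell_\infty$ regression via iteratively reweighted least squares. ICML, 2019.
\bibitem[GSTY26]{GSTY26} A.~Gu, B.~Shi, K.~Tian, H.~Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
\bibitem[HS94]{HS94} B.~Helffer, J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.}, 1994.
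\bibitem[JLLV26]{JLLV26} H.~Jia, A.~Laddha, Y.~T.~Lee, S.~Vempala. Reducing isotropy and volume to KLS: faster rounding and volume algorithms. 2026.
\bibitem[Kla23]{Kla23} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.}, 2023.
\bibitem[KN12]{KN12} R.~Kannan, H.~Narayanan. Random walks on polytopes and an affine interior point method for linear programming. \emph{Math. Oper. Res.}, 2012.
\bibitem[KV25]{KV25} Y.~Kook, S.~Vempala. Faster logconcave sampling from a cold start in high dimension. arXiv, May 2025.
\bibitem[KV26]{KV26} Y.~Kook, S.~Vempala. Thin-shell stability of Gaussian cooling: logconcave sampling with sesteric complexity from a cold start. arXiv:2609.15884.
\bibitem[LL26]{LL26} J.~Lu, Y.~Luo. Entropy hypocoercivity and query complexity for the bouncy particle sampler. arXiv:2610.25354.
\bibitem[LPST26]{LPST26} Y.~P.~Liu, R.~Peng, A.~Stepin, C.~Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
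\bibitem[LST21]{LST21} Y.~T.~Lee, R.~Shen, K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT, 2021.
\bibitem[Lu26]{Lu26} J.~Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. Preprint, 2026.
\bibitem[LZ88]{LZ88} T.~Lyons, W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 1988.
\bibitem[MSW96]{MSW96} J.~Matou\v{s}ek, M.~Sharir, E.~Welzl. A subexponential bound for linear programming. \emph{Algorithmica}, 1996.
\bibitem[MSWW26]{MSWW26} S.~Mitra, V.~Srinivasan, X.~Wang, A.~Wibisono. Accelerated mixing time of randomized Hamiltonian Monte Carlo. Preprint, 2026.
\bibitem[MV19]{MV19} O.~Mangoubi, N.~Vishnoi. Faster polytope rounding, sampling, and volume computation via a sub-linear ball walk. FOCS, 2019.
\bibitem[OAI26]{OAI26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
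\bibitem[PP14]{PP14} A.~Pakman, L.~Paninski. Exact Hamiltonian Monte Carlo for truncated multivariate Gaussians. \emph{J. Comput. Graph. Statist.}, 2014.
\bibitem[Tro12]{Tro12} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 2012.
\bibitem[Vil03]{Vil03} C.~Villani. \emph{Topics in Optimal Transportation}. AMS, 2003.
\end{thebibliography}

\end{document}
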